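\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\des}{{\rm des}}
\newcommand{\Ehr}{{\rm Ehr}}
\newcommand{\SYT}{{\rm SYT}}
\newcommand{\kK}{{\mathcal K}}
\newcommand{\pP}{{\mathcal P}}
\newcommand{\qQ}{{\mathcal Q}}
\newcommand{\wW}{{\mathcal W}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Descents and Schur positivity for generalized permutohedra]
{Descent formulas and Schur positivity for generalized permutohedra}
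\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $h^\ast$-polynomial of an arbor polytope is the ascent
enumerator of a set of words, on which the symmetric group
$\mathfrak{S}_n$ acts by permuting positions. The character of this
action extends naturally to a virtual character attached to any
lattice generalized permutohedron in $\mathbb{R}^{n+1}$. This paper
shows that the extension is always a genuine character. As a result,
the Ehrhart series of a half-open version of every such polytope is
given by a descent formula with nonnegative coefficients. For
matroid polytopes, the theorem confirms the conjecture of Berget and
Fink that the Schubert coefficients of every matroid, representable
or not, are nonnegative. More generally, arbitrary products of Schur
classes of generalized permutohedra are shown to have nonnegative
degree and to satisfy an inequality of Alexandrov--Fenchel type.
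\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $n$ be a positive integer and $E = \{0, 1,\dots,n\}$. For
$x \in \RR^E$ and $S \subseteq E$ we write $x(S) = \sum_{i \in S}
x_i$. The subject of this paper are the polytopes $\pP$ in $\RR^E$
given by
\begin{equation} \label{eq:defP}
x(S) \le \rho(S) \ \textrm{ for } S \subseteq E, \qquad
x(E) = \rho(E),
\end{equation}
where $\rho$ is an integer-valued submodular function with
$\rho(\varnothing) = 0$. These lattice polytopes will be called
\emph{generalized permutohedra}~\cite{Pos09}. They include the base
polytopes of matroids and the Minkowski sums of the simplices
$\Delta_I = {\rm conv}\{\be_i : i \in I\}$. With $x_0$ viewed as a
slack coordinate, they also include all integral polymatroids in
$\RR^n$.

Our starting point is a formula for one family of such polymatroids.
Given a preorder $\tau$ on $[n] := \{1, 2,\dots,n\}$, the
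\emph{preorder polytope} $\qQ_\tau$ of Athanasiadis and
Chapoton~\cite{AC26} consists of the points $x \in \RR_{\ge 0}^n$
with $x(J) \le |J|$ for every order ideal $J$ of $\tau$. Chapoton's
arbor polytopes~\cite{Cha25} are the special case in which $\tau$
comes from a rooted tree. Let $\wW_\tau$ be the set of words
$w \in [n]^n$ which have at least $|J|$ entries in $J$, for every
order ideal $J$, and let $\des(w)$ be the number of descents of $w$.
Then,
\begin{equation} \label{eq:arbor}
h^\ast(\qQ_\tau, t) = \sum_{w \in \wW_\tau} t^{n-1-\des(w)}.
\end{equation}
Athanasiadis, Xiao and Yan~\cite{AXY26} proved this for the arbors
called octopuses and conjectured it for all arbors. A descent
formula for all preorders was conjectured in~\cite{AC26} and was
obtained by Thawinrak~\cite{Tha26}.

The symmetric group $\fS_n$ acts on $\wW_\tau$ by permuting
positions. By the RSK correspondence, the right-hand side
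of~(\ref{eq:arbor}) depends only on the character of this action.
The words themselves arise because $\qQ_\tau$ is a Minkowski sum of
simplices, which most generalized permutohedra are not. The
character, however, has an evident extension. Given $\pP$, there are
unique integers $y_I$, indexed by the nonempty sets $I \subseteq E$,
such that
\[ \rho(S) = \sum_{I \cap S \ne \varnothing} y_I \]
for all $S \subseteq E$. Thus, $\pP$ is the signed Minkowski sum of
the $y_I \Delta_I$~\cite{ABD10}. Call a sequence $(I_1,\dots,I_n)$ of
subsets of $E$ \emph{admissible} if the union of any $k \ge 1$ of its
terms has more than $k$ elements. For $\sigma \in \fS_n$, set
\begin{equation} \label{eq:chi}
\chi_\pP(\sigma) = \sum_{(I_1,\dots,I_n)} \ \prod_{C} y_{I_C},
\end{equation}
where the sum ranges over the admissible sequences which are
constant on the cycles of $\sigma$, the product ranges over these
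cycles and $I_C$ is the value of the sequence on the cycle $C$. At
the identity, this is the formula of~\cite{Pos09, ABD10} for the
normalized $n$-dimensional volume of $\pP$. Let us expand
\[ \chi_\pP = \sum_{\lambda \vdash n} c_\lambda(\pP) \,
   \chi^\lambda \]
in the irreducible characters of $\fS_n$. If all $y_I$ are
nonnegative, then $\chi_\pP$ is a permutation character. In general,
there is massive cancellation in~(\ref{eq:chi}). Here is our first
main result.

\begin{theorem} \label{thm:char}
For every generalized permutohedron $\pP$ in $\RR^E$, all
$c_\lambda(\pP)$ are nonnegative integers. Thus, $\chi_\pP$ is the
character of a representation of $\fS_n$ whose dimension is the
normalized volume of $\pP$.
\end{theorem}

Our second main result extends~(\ref{eq:arbor}) to all generalized
permutohedra. Let $\pP^+$ be the half-open polytope obtained by
making the inequality in~(\ref{eq:defP}) strict whenever
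$0 \in S \ne E$. We denote by $\SYT(\lambda)$ the set of standard
Young tableaux of shape $\lambda$, by $\des(T)$ the number of
descents of such a tableau, by $\lambda'$ the conjugate partition and
by $s_\lambda$ the Schur function.

\begin{theorem} \label{thm:descent}
For every generalized permutohedron $\pP$ in $\RR^E$,
\begin{equation} \label{eq:descent}
\sum_{m \ge 0} \# \left( (m+1)\pP^+ \cap \ZZ^E \right) t^m =
\frac{\displaystyle \sum_{\lambda \vdash n} c_\lambda(\pP)
\sum_{T \in \SYT(\lambda)} t^{n-1-\des(T)}}{(1-t)^{n+1}}.
\end{equation}
Moreover, the Ehrhart polynomial of $\pP$ is given by
\begin{equation} \label{eq:Ehr}
\Ehr(\pP, m) = \sum_{|\lambda| \le n} c_\lambda(\pP) \,
s_{\lambda'}(1^m),
\end{equation}
where the numbers $c_\lambda(\pP)$ with $|\lambda| < n$, defined
in~{\rm (\ref{eq:c})}, are also nonnegative integers.
\end{theorem}

For matroids, Theorem~\ref{thm:char} settles a problem in Schubert
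calculus. Let $M$ be a connected matroid of rank $r$ on $E$, with
base polytope $\pP_M$. If $M$ is represented by a point of the
Grassmannian ${\rm Gr}(r, n+1)$, then the homology class of the
closure of the torus orbit of this point is a nonnegative combination
of Schubert classes. Speyer~\cite{Spe09} extended the definition of
this class to all matroids. Its coefficients, known as the
\emph{Schubert coefficients} of $M$, are the numbers
$c_\lambda(\pP_M)$; see Section~\ref{sec:descent}.

\begin{conjecture} {\rm (Berget--Fink~\cite{BF22})}
\label{conj:BF}
The Schubert coefficients of every matroid are nonnegative.
\end{conjecture}

\begin{corollary} \label{cor:BF}
Conjecture~\ref{conj:BF} is true.
\end{corollary}

The conjecture was known for matroids representable over some field
and for special families, such as sparse paving
matroids~\cite{Ham23}. Berget, Eur, Spink and Tseng~\cite{BEST23}
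expressed the Schubert coefficients as degrees of Schur classes of
their tautological classes. They proved nonnegativity and
log-concavity for products of Chern and Segre classes, that is, of
Schur classes of a single column or row. Theorem~\ref{thm:main}
below, from which all our results follow, does so for arbitrary
shapes. It is a combinatorial counterpart of the theorems of
Fulton--Lazarsfeld~\cite{FL83} and Ross--Toma~\cite{RT23} on ample
vector bundles, in a setting where there need be no vector bundle. An
earlier example of a normalized volume which is the dimension of a
representation of $\fS_n$ appears in~\cite{Liu12}.

Section~\ref{sec:descent} states Theorem~\ref{thm:main} and derives
the above results from it. The theorem is proven in
Section~\ref{sec:schur}, where the degree of a Schur class is
identified with the value of a Hodge--Riemann form at a product of
Vandermonde determinants, which is primitive by symmetry. The
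required Hodge--Riemann relations are deduced in
Sections~\ref{sec:sub} and~\ref{sec:towers} from those for Bergman
fans~\cite{AHK18, ADH23}. Section~\ref{sec:gen} gives an equivariant
refinement and an upper bound. For background on symmetric functions
we refer to~\cite[Chapter~7]{StaEC2}.

\section{Schur classes and the descent formula}
\label{sec:descent}

This section reduces the results of the introduction to a statement
about the Chow ring of the permutohedral variety. We recall the
description of this ring by piecewise polynomials
\cite{Bri96, BEST23}.

Each ordering $\pi = (\pi_0,\dots,\pi_n)$ of $E$ defines a
\emph{chamber} $z_{\pi_0} \ge \cdots \ge z_{\pi_n}$ in $\RR^E$.
Consider the continuous functions $g$ on $\RR^E$ which agree with a
polynomial $g_\pi$ on each chamber. Let $R = R^0 \oplus \cdots \oplus
R^n$ be the algebra of these functions, modulo the ideal generated by
the linear ones. The same algebra is obtained if one works on the
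hyperplane $z_0 = 0$. The sum
\begin{equation} \label{eq:loc}
\langle g \rangle = \sum_\pi \frac{g_\pi}
{(z_{\pi_0} - z_{\pi_1}) \cdots (z_{\pi_{n-1}} - z_{\pi_n})}
\end{equation}
is a polynomial in $z$, and its constant term is denoted by
$\deg(g)$. The map $\deg$ depends only on the component of $g$ in
$R^n$ and makes $R$ a Poincar\'e duality algebra. The functions
$\alpha_I = \max_{i \in I} z_i$ generate $R$. The number
$\deg(\alpha_{I_1} \cdots \alpha_{I_n})$ is a normalized mixed volume
of simplices. It equals one if $(I_1,\dots,I_n)$ is admissible and
zero otherwise~\cite[Section~9]{Pos09}.

Given $\pP$ and a symmetric function $g$, let $g[\pP]$ be the result
of replacing each power sum $p_k$ in $g$ by
\[ p_k[\pP] = \sum_I y_I \alpha_I^k. \]
Then $p_1[\pP]$ is the support function of $\pP$. If $v_\pi$ is the
vertex of $\pP$ at which the linear forms in the chamber of $\pi$ are
maximized, then $p_k[\pP] = \sum_i v_{\pi,i} z_i^k$ on this chamber.
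Hence, the class of $g[\pP]$ in $R$ does not change when $\pP$ is
translated. If $\pP \subset \RR_{\ge 0}^E$, then $g[\pP]_\pi$ is the
value of $g$ at the list of $\rho(E)$ variables in which $z_i$ occurs
$v_{\pi,i}$ times. We call $s_\lambda[\pP]$ a \emph{Schur class} of
$\pP$.

\begin{theorem} \label{thm:main}
Let $\pP_1,\dots,\pP_s$ be generalized permutohedra in $\RR^E$, let
$\lambda^1,\dots,\lambda^s$ be partitions of total size $d$ and let
$\Theta = \prod_{j=1}^s s_{\lambda^j}[\pP_j]$.
\begin{itemize}
\item[(a)] If $d = n$, then $\deg(\Theta) \ge 0$.
\item[(b)] If $d = n-2$, then the quadratic form $\ell \mapsto
\deg(\Theta \ell^2)$ on $R^1$ has at most one positive eigenvalue.
\end{itemize}
\end{theorem}

When all $\lambda^j$ are equal to $(1)$, these statements are the
nonnegativity of mixed volumes and the Alexandrov--Fenchel
inequality. We assume Theorem~\ref{thm:main} in the rest of this
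section.

\begin{proof}[Proof of Theorem~\ref{thm:char} and
Corollary~\ref{cor:BF}]
If $\sigma$ has cycle type $\mu$, then expanding $p_\mu[\pP]$ shows
that $\chi_\pP(\sigma) = \deg(p_\mu[\pP])$. Since $p_\mu =
\sum_\lambda \chi^\lambda(\sigma) s_\lambda$, we get
$c_\lambda(\pP) = \deg(s_\lambda[\pP]) \ge 0$. This number is an
integer, because the Schur functions are integer polynomials in the
elementary symmetric functions $e_k$ and
\[ \sum_{k \ge 0} e_k[\pP] = \prod_I (1 + \alpha_I)^{y_I}. \]

For a matroid $M$, the polynomial $s_\lambda[\pP_M]_\pi$ is the Schur
polynomial in the variables $z_i$ indexed by the lexicographically
first basis of $M$ with respect to $\pi$. Thus, $s_\lambda[\pP_M]$ is
the Schur class of the dual tautological subbundle class
$\mathcal{S}_M^\vee$ of~\cite{BEST23}. Its degree is the coefficient,
in the class of $M$, of the $n$-dimensional Schubert variety dual to
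$s_\lambda$. This proves the corollary for connected matroids. The
Schubert coefficients of a direct sum are nonnegative combinations of
products of those of the summands~\cite{Ham23}, so the general case
follows.
\end{proof}

Let $\beta = -\min_{i \in E} z_i = s_{(1)}[-\Delta_E]$. For
$|\lambda| \le n$ we set
\begin{equation} \label{eq:c}
c_\lambda(\pP) = \deg \left( s_\lambda[\pP] \,
\beta^{n-|\lambda|} \right).
\end{equation}
This is a nonnegative integer, for the same reasons.

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We use Brion's formula~\cite{Bri88} and the substitution
$q_i = 1 + z_i$ of~\cite[Section~10]{BEST23}. Suppose that $\rho$ is
submodular with rational values and that $\rho(E) \in \ZZ$. Brion's
formula states that the sum of the monomials $q^x$ over the integer
solutions of~(\ref{eq:defP}) is equal to
\begin{equation} \label{eq:Brion}
\sum_\pi \frac{q^{a_\pi}}
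{\prod_{j=1}^n (1 - q_{\pi_j}/q_{\pi_{j-1}})} =
q_0 q_1 \cdots q_n \sum_\pi \frac{q^{a_\pi} / q_{\pi_n}}
{\prod_{j=1}^n (z_{\pi_{j-1}} - z_{\pi_j})},
\end{equation}
where $a_\pi(S) = \lfloor \rho(S) \rfloor$ for all initial segments
$S$ of $\pi$. For $\pP$ itself we have $a_\pi = v_\pi$ and
$q^{v_\pi} = \sum_k e_k[\pP]_\pi$. Taking constant terms in $z$ gives
\[ \#(\pP \cap \ZZ^E) = \sum_{k=0}^n
   \deg(e_k[\pP] \, \beta^{n-k}). \]
The lattice points of $\pP^+$ are those of $\pP + \eps(\be_1 + \cdots
+ \be_n - n\be_0)$, for small rational $\eps > 0$. For this polytope
$a_\pi = v_\pi - \be_0 + \be_{\pi_n}$, and (\ref{eq:Brion}) gives
\[ \#(\pP^+ \cap \ZZ^E) = \deg(e_n[\pP]). \]

Since $p_k[m\pP] = m p_k[\pP]$, the dual Cauchy identity yields
$e_k[m\pP] = \sum_{\lambda \vdash k} s_\lambda[\pP] \,
s_{\lambda'}(1^m)$. This proves~(\ref{eq:Ehr}). It also
proves~(\ref{eq:descent}), because
\[ \sum_{m \ge 0} s_{\lambda'}(1^{m+1}) t^m =
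\frac{\sum_{T \in \SYT(\lambda')} t^{\des(T)}}{(1-t)^{n+1}} \]
for $\lambda \vdash n$ \cite[Section~7.19]{StaEC2} and transposition
replaces $\des(T)$ by $n-1-\des(T)$.
\end{proof}

\begin{example} \rm
(a) With a slack coordinate, $\qQ_\tau$ becomes the Minkowski sum
$\pP$ of the simplices $\Delta_{U(i) \cup \{0\}}$, where $U(i)$ is
the order filter generated by $i \in [n]$~\cite{AC26}. A word
$w \in [n]^n$ yields an admissible sequence if and only if it has at
most $|F|$ entries in each order filter $F$, that is, if and only if
$w \in \wW_\tau$. So $\chi_\pP$ is the permutation character of
$\wW_\tau$. The lattice points of $(m+1)\pP^+$ correspond to those of
$(m+1)\qQ_\tau$ with positive coordinates, and hence to those of
$m\qQ_\tau$. Thus, by the RSK correspondence, (\ref{eq:descent})
reduces to~(\ref{eq:arbor}).

(b) Let $n=3$ and let $\pP$ be the octahedron with vertices
$\be_i + \be_j$, for $i \ne j$. Then $y_I = 1$ for $|I| = 3$,
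$y_E = -2$ and the other $y_I$ vanish. The values of $\chi_\pP$ at
the identity, a transposition and a 3-cycle are $4$, $0$ and $-2$.
Hence, $\chi_\pP = 2\chi^{(2,1)}$, which is not a permutation
character, and the numerator in~(\ref{eq:descent}) is $4t$. \qed
\end{example}

\section{Hodge--Riemann relations for subalgebras}
\label{sec:sub}

This section shows that the Hodge--Riemann relations pass to certain
subalgebras. Let $A = A^0 \oplus \cdots \oplus A^N$ be a
finite-dimensional commutative graded real algebra, with
$A^0 = \RR$ and a linear map $\deg: A^N \to \RR$. It has
\emph{Poincar\'e duality} if all pairings $A^j \times A^{N-j} \to
\RR$ defined by $\deg$ are nondegenerate. Given a nonempty open
convex cone $\kK \subseteq A^1$, we call $(A, \kK)$ a \emph{K\"ahler
pair} if $A$ has Poincar\'e duality and
\begin{equation} \label{eq:HR}
(-1)^j \deg(\Omega v^2) > 0 \quad \textrm{for all nonzero }
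v \in A^j \textrm{ with } \Omega \omega v = 0,
\end{equation}
whenever $0 \le j \le N/2$, $\omega \in \kK$ and
$\Omega = \omega^{N-2j}$.

\begin{theorem} {\rm (Cattani~\cite{Cat08})} \label{thm:mixed}
For a K\"ahler pair, {\rm (\ref{eq:HR})} remains valid when $\Omega$
is any product of $N-2j$ elements of $\kK$. In particular,
multiplication by $\Omega$ is an isomorphism $A^j \to A^{N-j}$.
\end{theorem}

The following proposition can be extracted from the decomposition
theorem of Amini, Huh and Larson~\cite{AHL25}. We give a short direct
proof.

\begin{proposition} \label{prop:sub}
Let $(A, \kK)$ be a K\"ahler pair. Let $B$ be the subalgebra
generated by elements $\ell_1,\dots,\ell_s$ of the closure of $\kK$
and let $\kK_B$ be the set of their linear combinations with positive
coefficients. If $B$ has Poincar\'e duality with respect to
$\deg: B^N \to \RR$, then $(B, \kK_B)$ is a K\"ahler pair.
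\end{proposition}

The proof compares norms. Fix $\omega \in \kK$. The letter $\Omega$
will stand for a product of elements of $\kK$, with as many factors
as the context requires. For $j \le N/2$ and $\Omega$ with $N-2j$
factors, we define a norm on $A^j$ by induction on $j$. By
Theorem~\ref{thm:mixed}, every $v \in A^j$ can be written uniquely as
$v = v_0 + \omega v_1$, with $v_1 \in A^{j-1}$ and
$\Omega \omega v_0 = 0$. We set
\[ \delta_\Omega(v) = \| v_1 \|_{\Omega\omega^2}, \qquad
\| v \|_\Omega^2 = (-1)^j \deg(\Omega v_0^2) +
\delta_\Omega(v)^2, \]
where $\delta_\Omega(v) = 0$ for $j=0$. Note that $\deg(\Omega v^2) =
\deg(\Omega v_0^2) + \deg(\Omega \omega^2 v_1^2)$. By induction,
$A^j$ has an orthonormal basis in which the form $\deg(\Omega uv)$ is
diagonal, with entries $\pm 1$. Consequently,
\begin{align}
\| v \|_\Omega &= \max \{ \deg(\Omega uv) : u \in A^j, \
\| u \|_\Omega \le 1 \}, \label{eq:n1} \\
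\delta_\Omega(v) &= \max \{ \deg(\Omega \omega uv) : u \in A^{j-1},
\ \| u \|_{\Omega\omega^2} \le 1 \}, \label{eq:n2} \\
\| v \|_\Omega^2 &\le (-1)^j \deg(\Omega v^2) +
2\delta_\Omega(v)^2. \label{eq:n3}
\end{align}
Let us call $\ell \in A^1$ \emph{small} if both $\ell$ and
$\omega - \ell$ belong to $\kK$.

\begin{lemma} \label{lem:norm}
There is a constant $C$, depending only on $N$, such that
\[ |\deg(\Gamma u)| \le C \deg(\Gamma \omega^j)^{1/2} \,
   \| u \|_{\omega^{N-2j}} \]
for all $j \le N/2$, all $u \in A^j$ and all products $\Gamma$ of
$N-j$ small elements.
\end{lemma}

\begin{proof}
We first show that, for small $\ell$ and $v \in A^j$,
\begin{align}
\| v \|_{\Omega\ell} &\le 4^j \, \| v \|_{\Omega\omega}
&& (2j+1 \le N), \label{eq:res} \\
\| \ell v \|_{\Omega} &\le \sqrt{3} \cdot 4^j \,
\| v \|_{\Omega\ell\omega} && (2j+2 \le N). \label{eq:gys}
\end{align}
For $j=0$, (\ref{eq:res}) holds because
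$\deg(\Omega(\omega - \ell)) > 0$.

Assume~(\ref{eq:res}) in degree $j$. Together with~(\ref{eq:n1}), it
gives
\begin{align*}
|\deg(\Omega \ell^2 v^2)| &\le \| v \|^2_{\Omega\ell^2} \le
16^j \, \| v \|^2_{\Omega\ell\omega}, \\
\deg(\Omega \omega \ell uv) &\le \| u \|_{\Omega\ell\omega}
\| v \|_{\Omega\ell\omega} \le 4^j \, \| u \|_{\Omega\omega^2}
\| v \|_{\Omega\ell\omega}
\end{align*}
for $u, v \in A^j$. Applying (\ref{eq:n2}) and~(\ref{eq:n3}) to
$\ell v$, we get~(\ref{eq:gys}) in degree $j$.

Next, assume~(\ref{eq:gys}) in degree $j$. For $v \in A^{j+1}$ and
$u \in A^j$ we have
\[ \deg(\Omega \ell \omega uv) \le \| \ell u \|_{\Omega\omega}
\| v \|_{\Omega\omega} \le \sqrt{3} \cdot 4^j \,
\| u \|_{\Omega\ell\omega^2} \| v \|_{\Omega\omega}. \]
By (\ref{eq:n2}) and~(\ref{eq:n3}), it follows that
\[ \| v \|^2_{\Omega\ell} \le (-1)^{j+1} \deg(\Omega \ell v^2) +
   6 \cdot 16^j \, \| v \|^2_{\Omega\omega}. \]
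Adding the same inequality for the small element $\omega - \ell$
gives $\| v \|^2_{\Omega\ell} \le 13 \cdot 16^j \,
\| v \|^2_{\Omega\omega}$. This implies~(\ref{eq:res}) in degree
$j+1$ and completes the induction.

Finally, write $\Gamma = \Omega \Lambda$, where $\Lambda$ is the
product of $j$ of the factors. Then $|\deg(\Gamma u)| \le
\| \Lambda \|_\Omega \| u \|_\Omega$. Up to constant factors,
repeated use of~(\ref{eq:gys}) bounds $\| \Lambda \|_\Omega$ by
$\| 1 \|_{\Gamma\omega^j} = \deg(\Gamma\omega^j)^{1/2}$, and repeated
use of~(\ref{eq:res}) bounds $\| u \|_\Omega$ by
$\| u \|_{\omega^{N-2j}}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
After rescaling the $\ell_i$, it suffices to verify~(\ref{eq:HR}) for
$\omega_0 = \ell_1 + \cdots + \ell_s$. Fix $a \in \kK$. For
$\eps > 0$ we apply the above to $\omega = \omega_0 + 2\eps a$ and
write $\| u \|_\eps$ for $\| u \|_{\omega^{N-2i}}$, where
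$u \in A^i$. The elements $\eps a$ and $\ell_k + \eps a$ are small,
and $\ell_k$ is their difference. Hence, every element of $B$ is a
polynomial in these small elements, with coefficients independent of
$\eps$. For fixed $q \ge 0$ and $b \in B^{N-i-q}$,
Lemma~\ref{lem:norm} therefore gives
\begin{equation} \label{eq:O}
|\deg((\eps a)^q \, bu)| \le O(\eps^{q/2}) \, \| u \|_\eps
\end{equation}
as $\eps \to 0$, uniformly in $u \in A^i$.

Let $v \in B^j$ be nonzero, with $\omega_0^{N-2j+1} v = 0$. Then
$\omega^{N-2j+1} v$ is a sum of terms $(\eps a)^q b$ with $q \ge 1$
and $b \in B$. By (\ref{eq:n2}), (\ref{eq:n3}) and~(\ref{eq:O}),
\[ \| v \|_\eps^2 \le (-1)^j \deg(\omega_0^{N-2j} v^2) + O(\eps). \]
On the other hand, there exists $b \in B^{N-j}$ with $\deg(bv) = 1$.
The case $q=0$ of~(\ref{eq:O}) shows that $\| v \|_\eps$ stays
bounded away from zero. Thus,
$(-1)^j \deg(\omega_0^{N-2j} v^2) > 0$.
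\end{proof}

\section{Towers of projective bundles}
\label{sec:towers}

This section constructs the K\"ahler pairs which will be needed. For
a generalized permutohedron $\pP \subset \RR_{\ge 0}^E$ with
$r = \rho(E) \ge 1$, let
\[ f_\pP(\xi) = \sum_{k=0}^r (-1)^k e_k[\pP] \, \xi^{r-k}. \]
On the chamber of $\pi$, this is $\prod_i (\xi - z_i)^{v_{\pi,i}}$. A
\emph{tower} is a graded algebra
\[ B = R[\xi_1,\dots,\xi_s] / (f_1(\xi_1),\dots,f_s(\xi_s)), \]
where the $\xi_i$ have degree one and each $f_i$ is of one of the
following types:
\begin{itemize}
\item[(I)] $f_i = f_\pP$ for some $\pP$ as above, which may depend on
$i$;
\item[(II)] $f_i(\xi) = \prod_{j \in J} (\xi - \xi_j)$ for some
nonempty set $J \subseteq [i-1]$.
\end{itemize}
Let $r_i$ be the degree of $f_i$ and $N = n + \sum_i (r_i - 1)$. The
monomials $\prod_i \xi_i^{a_i}$ with $0 \le a_i < r_i$ form a basis
of $B$ over $R$. We define $\deg_B: B^N \to \RR$ by applying $\deg$
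to the coefficient of $\prod_i \xi_i^{r_i-1}$. Adjoining a root of a
monic homogeneous polynomial preserves Poincar\'e duality, since the
new pairing is block triangular. So $B$ has Poincar\'e duality. Let
$\kK_B$ be the cone of linear combinations of all $\alpha_I$ and all
$\xi_i$ with positive coefficients.

\begin{proposition} \label{prop:tower}
For every tower $B$, the pair $(B, \kK_B)$ is a K\"ahler pair.
\end{proposition}

Hodge--Riemann relations for projective bundle rings of tautological
classes of matroids are due to Larson and Partida~\cite{LP26}, and
products of Bergman fans serve as models of such bundles
in~\cite[Section~9]{BEST23}. Since we need polymatroids and steps of
type~(II), we give a full proof. It embeds $B$ in the Chow ring of a
fan.

We first recall the facts to be used. Let $M$ be a loopless matroid
of rank $r \ge 1$ on a set $G$, with a chosen element $g_0$. Its
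\emph{Bergman fan} is supported on the $(r-1)$-dimensional set $Z_M$
of vectors $u \in \RR^G$ with $u_{g_0} = 0$ whose maximum on each
circuit is attained at least twice. If $M$ has no circuits, then
$Z_M$ is a vector space. Let $Z$ be an $N$-dimensional product of
such sets, lying in the product $V$ of the spaces $\{u_{g_0} = 0\}$.
Suppose that $Z$ is the support of a subfan $\Sigma$ of a complete
projective unimodular fan in $V$. Let $A(\Sigma)$ be the algebra of
continuous piecewise polynomials on $\Sigma$, modulo the ideal
generated by the linear functions. Let $\kK$ be the cone of classes
of strictly convex piecewise linear functions on the complete fan.
Its closure contains the classes of the convex ones.

Intersection with the tropical cycle $Z$, with all weights one,
defines a map $\deg_Z: A^N(\Sigma) \to \RR$. It is unchanged under
refinement of $\Sigma$ and is multiplicative for Cartesian
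products~\cite{AR10}. It is nonnegative on the product of a
nonnegative piecewise linear function with $N-1$ convex ones. Most
importantly, \emph{$(A(\Sigma), \kK)$ is a K\"ahler pair}. Indeed,
Bergman fans are Lefschetz fans~\cite{AHK18}, products of Lefschetz
fans are Lefschetz, and for simplicial fans admitting a strictly
convex function this property depends only on the support
\cite[Theorem~1.6 and Section~5]{ADH23}.

\begin{lemma} \label{lem:torsion}
Suppose that $Z = \RR^n \times Z'$, with coordinates $z$ on the first
factor and $u$ on the second. Let $g$ be a homogeneous piecewise
polynomial on $\Sigma$ and let $D(z)$ be a nonzero homogeneous
polynomial. If $D(z) g$ lies in the ideal of piecewise polynomials
generated by the coordinates $u$, then $g = 0$ in $A(\Sigma)$.
\end{lemma}

\begin{proof}
The hypothesis passes to multiples of $g$. By Poincar\'e duality, it
therefore suffices to show that $\deg_Z(g) = 0$ when $g$ has degree
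$N$. Let $m$ be the degree of $D$ and choose $b \in \ZZ^n$ with
$D(b) \ne 0$. For $\zeta \in \RR^m$, set
$\eta = \max(0, \zeta_1,\dots,\zeta_m)$. The function
$\tilde{g}(z, u, \zeta) = g(z + \eta b, u)$ is piecewise polynomial
on a suitable fan with support $Z \times \RR^m$. By hypothesis,
$D(z + \eta b) \tilde{g}$ vanishes modulo linear functions. Also
modulo linear functions,
\[ D(z + \eta b) \equiv D(b) \eta^m \equiv D(b) \varphi, \qquad
\textrm{where } \varphi = \prod_{i=1}^m (\eta - \zeta_i). \]
The function $\varphi$ is supported on the negative orthant, where
$\eta = 0$, and $\deg_{\RR^m}(\varphi) = 1$. Hence,
$\varphi \tilde{g} = \varphi(\zeta) g(z,u)$ and
$0 = \deg_{Z \times \RR^m}(\varphi \tilde{g}) = \deg_Z(g)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
We identify $\RR^n$ with the hyperplane $z_0 = 0$. To each
$i \in [s]$ we attach a loopless matroid $M_i$ of rank $r_i$, with
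its own set of coordinates $u$, and a convex piecewise linear
function $\hat{\xi}_i$.

For $f_i = f_\pP$ of type~(I), let $M_i$ be the natural matroid of
the polymatroid $\rho$~\cite{Hel74}. Its ground set is a disjoint
union of sets $G_k$ of size $\rho(\{k\})$, for $k \in E$. Its bases
are the sets $F$ such that $(|F \cap G_k|)_{k \in E} \in \pP$. We
write $z_e = z_k$ for $e \in G_k$ and set
$\hat{\xi}_i = \max_e (z_e + u_e)$. For $f_i$ of type~(II), let $M_i$
be the matroid on $J$ without circuits and set
$\hat{\xi}_i = \max_{j \in J} (\hat{\xi}_j + u_j)$.

Let $Z = \RR^n \times Z_{M_1} \times \cdots \times Z_{M_s}$, which
has dimension $N$. Choose the complete fan so that $Z$ is the support
of a subfan $\Sigma$ and all $\alpha_I$ and $\hat{\xi}_i$ are linear
on its cones. Pulling back functions of $z$ gives a homomorphism
$R \to A(\Sigma)$.

\smallskip
\emph{Step 1: $f_i(\hat{\xi}_i) = 0$ in $A(\Sigma)$, where $\xi_j$ is
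replaced by $\hat{\xi}_j$ in the coefficients.} For type~(II), this
holds because $\prod_{j \in J} (\hat{\xi}_i - \hat{\xi}_j - u_j)$ is
the zero function. For type~(I), choose for every $\pi$ a basis
$F_\pi$ of $M_i$ with $|F_\pi \cap G_k| = v_{\pi,k}$ for all $k$. Let
$z$ lie in the chamber of $\pi$, so that $F_\pi$ has maximum
$z$-weight, and let $u \in Z_{M_i}$. For $e \notin F_\pi$, the
maximum of $u$ on the unique circuit in $F_\pi \cup \{e\}$ is
attained at some $e' \in F_\pi$. Exchanging $e'$ for $e$ gives a
basis, so $z_{e'} \ge z_e$. It follows that the maximum defining
$\hat{\xi}_i$ is attained in $F_\pi$. Thus, over this chamber,
\begin{equation} \label{eq:local}
f_i(\hat{\xi}_i) = \prod_{e \in F_\pi} (\hat{\xi}_i - z_e) -
\prod_{e \in F_\pi} (\hat{\xi}_i - z_e - u_e),
\end{equation}
the second product being zero. Viewed as a function on all of $Z$,
the right-hand side of~(\ref{eq:local}) lies in the ideal generated
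by the $u_e$. Let $D(z) = \prod_{k<l} (z_k - z_l)$. The function
which equals $D$ on the chamber of $\pi$ and zero elsewhere is
continuous. Multiplying~(\ref{eq:local}) by it and summing over $\pi$
shows that $D(z) f_i(\hat{\xi}_i)$ lies in the same ideal. The claim
now follows from Lemma~\ref{lem:torsion}.

\smallskip
\emph{Step 2: the resulting homomorphism $B \to A(\Sigma)$ is
injective.} Let $\omega$ be the sum of all functions $\alpha_I$ and
$\hat{\xi}_i$ on $V$. Suppose that $\omega$ is linear on a line
through the origin. By convexity, so is every summand. For $\alpha_E$
this forces $z = 0$ on the line. For $\hat{\xi}_1,
\hat{\xi}_2,\dots$ in turn, it forces all coordinates $u$ to vanish
there, a contradiction. So $\omega$ is the support function of a
full-dimensional polytope. After adding a linear function, we have
$\omega \ge a$ for some strictly convex piecewise linear function
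$a$. Therefore,
\[ \deg_Z(\omega^N) - \deg_Z(a^N) = \sum_{k=0}^{N-1}
   \deg_Z \left( (\omega - a) \, \omega^k a^{N-1-k} \right) \ge 0 \]
and $\deg_Z(\omega^N) > 0$. The homomorphism is thus nonzero on the
one-dimensional space $B^N$. By Poincar\'e duality for $B$, it is
injective.

\smallskip
It follows that $\deg_Z$ restricts to a nonzero multiple of $\deg_B$.
The multiple is positive, since $\alpha_E^n \prod_i \xi_i^{r_i-1}$
has $\deg_B$ equal to one and maps to a product of convex functions.
Proposition~\ref{prop:sub} now completes the proof.
\end{proof}

\section{Schur positivity}
\label{sec:schur}

This section completes the proof of Theorem~\ref{thm:main}. Passing
from products of projective bundles to flag bundles by means of
antisymmetric classes is an idea from the theory of geometric
quotients~\cite{ES89}. The next lemma is the classical Gysin formula
for Grassmann bundles, in this guise.

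Let $f(\xi) = \sum_{k=0}^r (-1)^k e_k(f) \xi^{r-k}$ be a monic
polynomial over a commutative ring. For a symmetric function $g$ we
write $g(f)$ for the value of $g$ at the formal roots of $f$.

\begin{lemma} \label{lem:gysin}
Let $l \le r$ and let $\mu$ be a partition with at most $l$ parts.
The coefficient of $(\xi_1 \cdots \xi_l)^{r-1}$ in the remainder of
\[ s_\mu(\xi_1,\dots,\xi_l) \, (\xi_1 \cdots \xi_l)^{r-l}
   \prod_{i<j} (\xi_i - \xi_j)^2 \]
modulo $f(\xi_1),\dots,f(\xi_l)$ is equal to
$(-1)^{\binom{l}{2}} \, l! \, s_\mu(f)$.
\end{lemma}

\begin{proof}
The given polynomial equals $(-1)^{\binom{l}{2}}
\det(\xi_k^{\mu_i+r-i})_{i,k} \det(\xi_k^{j-1})_{j,k}$. In one
variable, the coefficient of $\xi^{r-1}$ in the remainder of
$\xi^{r-1+a}$ is $h_a(f)$, where $h_a$ is the complete homogeneous
symmetric function and $h_a = 0$ for $a<0$. Expanding both
determinants, we obtain $(-1)^{\binom{l}{2}} \, l! \,
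\det(h_{\mu_i-i+j}(f))$. The Jacobi--Trudi identity finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider first one factor $s_\lambda[\pP]$ of $\Theta$, where
$\lambda$ has $k \ge 1$ parts. By translating $\pP$, we may assume
that $\pP \subset \RR_{\ge 0}^E$ and $r = \rho(E) \ge k$. We adjoin
variables $\xi_{l,i}$, for $1 \le i \le l \le k$, in order of
decreasing $l$ and subject to the relations
\[ f_\pP(\xi_{k,i}) = 0, \qquad
\prod_{j=1}^{l+1} (\xi_{l,i} - \xi_{l+1,j}) = 0 \quad
\textrm{for } l < k. \]
We set
\[ \Phi = \prod_{l=1}^k \, \prod_{i<j} (\xi_{l,i} - \xi_{l,j}),
\qquad \Omega = \prod_{l=1}^k
(\xi_{l,1} \cdots \xi_{l,l})^{m_l}, \]
where $m_l = \lambda_l - \lambda_{l+1} + 1$ for $l<k$ and
$m_k = \lambda_k + r - k$.

Starting from $\Omega \Phi^2$, we extract the top coefficient in the
variables of level $l = 1, 2,\dots,k$ in turn. Put
$\lambda_{k+1} = 0$. Lemma~\ref{lem:gysin} applies at level $l$ with
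\[ \mu = (\lambda_1 - \lambda_{l+1},\dots,
          \lambda_l - \lambda_{l+1}). \]
Indeed, for $l<k$ it produces a multiple of
$s_\mu(\xi_{l+1,1},\dots,\xi_{l+1,l+1})$, and multiplication by
$(\xi_{l+1,1} \cdots \xi_{l+1,l+1})^{\lambda_{l+1} - \lambda_{l+2}}$
turns this into the Schur polynomial required at level $l+1$. The
final result is $s_\lambda[\pP] \prod_{l=1}^k
(-1)^{\binom{l}{2}} \, l!$.

We now carry out this construction for all factors of $\Theta$, with
disjoint sets of variables, and obtain a tower $B$. From now on,
$\Phi$ and $\Omega$ denote the products over all factors and $p$
denotes the degree of $\Phi$. We have shown that there is a constant
$c > 0$ such that
\begin{equation} \label{eq:key}
(-1)^p \deg_B(g \, \Omega \Phi^2) = c \, \deg(g \, \Theta)
\qquad \textrm{for all } g \in R^{n-d}.
\end{equation}
Here $\Omega$ has degree $N - 2p - (n-d)$, as a count of degrees in
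the extraction shows.

Let $W$ be the product of the symmetric groups which permute the
variables within each level. It acts on $B$, preserves $\deg_B$ and
acts on $\Phi$ by the sign character. Every polynomial over $R$ on
which $W$ acts by the sign character is divisible by $\Phi$. Hence,
the operator
\[ {\rm Alt}(u) = \frac{1}{|W|} \sum_{\sigma \in W}
   {\rm sign}(\sigma) \, \sigma(u) \]
vanishes on $B^{p-1}$ and maps $B^p$ into $\RR \Phi$. Moreover, for
every $W$-invariant element $b$ we have
\begin{equation} \label{eq:alt}
\deg_B(b \, \Phi u) = \deg_B(b \, \Phi \, {\rm Alt}(u)).
\end{equation}
Let $\omega \in \kK_B$ be the sum of all $\alpha_I$ and all adjoined
variables. For $\eps > 0$, let $\Omega_\eps$ be obtained from
$\Omega$ by replacing each variable $\xi$ by $\xi + \eps\omega$. Both
$\omega$ and $\Omega_\eps$ are $W$-invariant, and $\Omega_\eps$ is a
product of elements of $\kK_B$. By Proposition~\ref{prop:tower} and
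Theorem~\ref{thm:mixed}, the inequality~(\ref{eq:HR}) applies to
them.

(a) By~(\ref{eq:alt}), the element $\Omega_\eps \omega \Phi$ pairs to
zero with $B^{p-1}$, so it is zero. Thus, (\ref{eq:HR}) gives
$(-1)^p \deg_B(\Omega_\eps \Phi^2) \ge 0$. Letting $\eps \to 0$ and
using~(\ref{eq:key}), we conclude that $\deg(\Theta) \ge 0$.

(b) The elements $\ell \in R^1$ with
$\deg_B(\Omega_\eps \omega \ell \, \Phi^2) = 0$ form a subspace of
codimension at most one. For such $\ell$, the element
$\Omega_\eps \omega \ell \, \Phi$ pairs to zero with $B^p$,
by~(\ref{eq:alt}), so it is zero. Applying~(\ref{eq:HR}) to
$\ell \Phi \in B^{p+1}$ gives
$(-1)^p \deg_B(\ell^2 \Omega_\eps \Phi^2) \le 0$. This quadratic form
in $\ell \in R^1$ therefore has at most one positive eigenvalue. The
same holds for its limit as $\eps \to 0$, which is
$c \deg(\Theta \ell^2)$.
\end{proof}

\section{Generalizations}
\label{sec:gen}

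For $|\lambda| > n$, the sum~(\ref{eq:loc}) attaches to
$s_\lambda[\pP]$ a polynomial of degree $|\lambda| - n$, namely its
torus-equivariant degree. The following statement refines
Theorem~\ref{thm:char}.

\begin{theorem} \label{thm:equiv}
For every generalized permutohedron $\pP \subset \RR_{\ge 0}^E$ and
every partition $\lambda$, the polynomial
$\langle s_\lambda[\pP] \rangle$ has nonnegative integer
coefficients.
\end{theorem}

\begin{proof}
Given $i \in E$, add a new element $i'$ to $E$. Let $\pP'$ be defined
by $\rho'(S) = \rho(\bar{S})$, where $\bar{S}$ is obtained from $S$
by replacing $i'$ with $i$. The function $\rho'$ is submodular, since
$\rho$ is monotone. Moreover, $s_\lambda[\pP']$ is obtained from
$s_\lambda[\pP]$ by substituting $\max(z_i, z_{i'})$ for $z_i$.

Inserting $i'$ between consecutive entries $a, b$ of an ordering
multiplies the reciprocal of the denominator in~(\ref{eq:loc}) by
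$(z_a - z_{i'})^{-1} - (z_b - z_{i'})^{-1}$. Inserting it after the
last entry $a$ gives the factor $(z_a - z_{i'})^{-1}$. Summed over
all positions after $i$, these factors telescope to
$(z_i - z_{i'})^{-1}$. The same holds with $i$ and $i'$ interchanged.
Hence, $\langle s_\lambda[\pP'] \rangle$ is the divided difference of
$\langle s_\lambda[\pP] \rangle$ in the variable $z_i$, at the points
$z_i$ and $z_{i'}$.

Now perform this operation $a_i$ times for each $i \in E$, where
$\sum_i a_i = |\lambda| - n$, and let $\pP''$ be the resulting
polytope. The coefficient of $\prod_i z_i^{a_i}$ in
$\langle s_\lambda[\pP] \rangle$ is then equal to $c_\lambda(\pP'')$,
and Theorem~\ref{thm:char} applies.
\end{proof}

Nonnegativity also yields a sharp upper bound for the Schubert
coefficients.

\begin{corollary} \label{cor:upper}
If $M$ is a matroid of rank $r$ on $E$ and $U$ is the uniform matroid
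of rank $r$ on $E$, then $c_\lambda(\pP_M) \le c_\lambda(\pP_U)$ for
every $\lambda \vdash n$.
\end{corollary}

\begin{proof}
For fixed $\pi$, any function of the extreme vertex $v_\pi$ is a
valuation on generalized permutohedra. By~(\ref{eq:loc}), so is
$c_\lambda$. It vanishes on polytopes of dimension less than $n$, by
Theorem~\ref{thm:char}. Hence, it is additive over the maximal cells
of a matroid subdivision. The rank function of $M$ induces a matroid
subdivision of $\pP_U$ which has $\pP_M$ as a cell~\cite{Spe08}. All
other cells contribute nonnegatively.
\end{proof}

Our proof does not exhibit objects counted by $c_\lambda(\pP)$, nor a
natural module with character $\chi_\pP$. For preorder polytopes,
both are supplied by the set of words $\wW_\tau$.

\begin{question}
Is there a combinatorial interpretation of $c_\lambda(\pP)$ which is
valid for all generalized permutohedra?
\end{question}

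\end{document}
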